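\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\T}{\mathsf T}
\newcommand{\E}{\mathsf E}
\newcommand{\KC}{\mathrm{KC}}
\newcommand{\KH}{H^{\mathrm{Kato}}}
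\newcommand{\an}{\mathrm{an}}
\newcommand{\Berk}{\mathrm{Berk}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\isoto}{\xrightarrow{\sim}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}

\title{Kato's Hasse principle for arithmetic schemes\\ at the residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kato conjectured that the Brauer--Hasse--Noether sequence extends to an exact complex of Galois cohomology groups on every regular proper arithmetic scheme. Kerz and Saito proved this for coefficients invertible on the scheme. We prove it for all finite coefficients and in all dimensions, over the rings of integers of $p$-adic fields and of number fields. For projective schemes we also prove the corresponding conjectures over local and global fields of positive characteristic.

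These results follow from a calculation valid for singular and non-proper schemes: Kato homology over a local field or its ring of integers is the homology of a Berkovich space. Equivalently, it is dual to weight zero $\mathbb A^1$-motivic cohomology with supports. The proof replaces prime-to-$\ell$ alterations by Galois alterations twisted by a Godeaux--Serre curve. The residue characteristic is handled by $A_{\inf}$-cohomology and by tilting.
\end{abstract}

\tableofcontents

\section{Introduction}

Kato \cite{Kat86} proposed that the reciprocity law for the Brauer group of a global field is the one-dimensional case of a statement about all arithmetic schemes. To a scheme $X$ of finite type over $\Z$, or over the ring of integers of a local field, he attached a homological complex $\KC(X,\Z/n)$:
\[
\cdots\to\bigoplus_{\delta(x)=a}H^{a+1}(\kappa(x),\Z/n(a))\to\cdots\to\bigoplus_{\delta(x)=1}H^{2}(\kappa(x),\Z/n(1))\to\bigoplus_{\delta(x)=0}H^{1}(\kappa(x),\Z/n).
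\]
Here $\delta(x)$ is the dimension of the closure of $x$ in a compactification of $X$ over the base. In characteristic $p$ one sets $\Z/p^r(a)=W_r\Omega^a_{\log}[-a]$. The homology groups $\KH_a(X,\Z/n)$ measure the difference between motivic and \'etale motivic cohomology in top weight. Kato conjectured that they essentially vanish when $X$ is regular and proper.

Kerz and Saito \cite{KS12} proved this when $n$ is invertible on $X$. That hypothesis is a serious one: on a scheme which is proper and flat over $\Z$, no integer $n>1$ is invertible. This paper removes it.

\subsection{Kato homology and Berkovich spaces}

Let $k$ be a non-archimedean local field, with ring of integers $\cO$, uniformiser $\pi$, and residue field $\F$ of characteristic $p$. Let $\cC$ be the category of separated $\cO$-schemes of finite type if $\operatorname{char}k=0$, and of quasi-projective $\cO$-schemes if $\operatorname{char}k=p$.

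For $X\in\cC$, let $X^\an$ be the locally compact space of pairs $(x,|\cdot|)$, where $x\in X$ and $|\cdot|$ is a non-archimedean absolute value on $\kappa(x)$ with $|\cO|\le1$ and $|\pi|<1$. If $X$ is a $k$-variety then $X^\an=X^\Berk\times\mathbb R_{>0}$, where $X^\Berk$ is the usual Berkovich space. We write $H_a^{\mathrm{BM}}(-,\Z/n)$ for the dual of $H^a_c(-,\Z/n)$.

\begin{theorem}\label{thm:main}
For all $X\in\cC$, $n\ge1$ and $a\in\Z$ there is an isomorphism of finite groups
\[
\KH_a(X,\Z/n)\cong H_a^{\mathrm{BM}}(X^\an,\Z/n).
\]
In particular:
\begin{enumerate}
\item Varieties over local fields: if $X$ lies over $k$, then $\KH_{a+1}(X,\Z/n)\cong H_a^{\mathrm{BM}}(X^\Berk,\Z/n)$.
\item Motivic description: if $X$ is proper over $\cO$, then $\KH_a(X,\Z/n)$ is dual to $H^a$ of
\[
\fib\big(\Z(0)^{\mathbb A}(X)\to\Z(0)^{\mathbb A}(X_k)\big)/n,
\]
where $\Z(0)^{\mathbb A}$ is the weight zero $\mathbb A^1$-motivic cohomology of Bachmann--Elmanto--Morrow \cite{BEM}.
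\end{enumerate}
\end{theorem}

Part (2) turns Kato's local conjecture into a question about the motivic cohomology of regular schemes. By \cite[Theorem 1.1(6)]{BEM} one has $\Z(0)^{\mathbb A}=R\Gamma_\cdh(-,\Z)$. This agrees with Nisnevich cohomology on smooth schemes over Dedekind domains \cite[Corollary 9.12]{BEM}, while the case of general regular schemes is left open there. We prove the case we need, in which arbitrary ramification is allowed.

\begin{theorem}\label{thm:regular}
Let $X$ be a connected regular Noetherian scheme of finite dimension, which either lies over a field or is essentially of finite type over $\Z_p$. Then $R\Gamma_\cdh(X,\Z)=\Z$.
\end{theorem}

\subsection{Kato's conjectures}

For a variety $Y$ over a global field $K$, or over a completion $K_v$, we define $\KC(Y,\Z/n)$ by the formula above with $\delta(x)=\dim\overline{\{x\}}+1$.

\begin{theorem}\label{thm:kato}
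Let $n\ge1$ be any integer.
\begin{enumerate}
\item Local fields: if $X\in\cC$ is regular, proper and flat over $\cO$, then $\KC(X,\Z/n)$ is exact.
\item Number rings: let $K$ be a number field, $U\subset\Spec\cO_K$ a non-empty open, and $X$ a connected regular scheme which is proper and flat over $U$. Then the homology of
\[
\fib\Big(\KC(X,\Z/n)\to\bigoplus_{v\notin U}\KC(X_{K_v},\Z/n)\Big)
\]
is $\Z/n$, concentrated in degree $0$. The sum includes the archimedean places.
\item Global function fields: let $K$ be a global field of characteristic $p$, and $X$ a connected smooth projective $K$-variety. Then
\[
\KH_a(X,\Z/n)\to\bigoplus_v\KH_a(X_{K_v},\Z/n)
\]
is bijective for $a>1$, and is injective with cokernel $\Z/n$ for $a=1$. Moreover, let $L$ be any function field in $d$ variables over $K$, and $L_v$ the total ring of fractions of $L\otimes_KK_v$. Then
\[
H^{d+2}(L,\Z/n(d+1))\to\prod_vH^{d+2}(L_v,\Z/n(d+1))
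\]
is injective.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are Conjectures 0.2 and 0.3 in the numbering of \cite{KS12}. Part (3) is the function field case of Conjectures 1 and 2 in the numbering of \cite{Jan16}. One restriction remains: in (1), when $k$ has characteristic $p$, the definition of $\cC$ requires $X$ to be projective and not merely proper.

\begin{corollary}\label{cor:chow}
Let $X$ be a connected regular scheme of dimension $d$, proper and flat over $\Z$, and let $n$ be odd. Then for all $q\ge0$ the cycle map $\mathrm{CH}^d(X,q;\Z/n)\to H^{2d-q}_\et(X,\Z/n(d))$ is an isomorphism of finite groups.
\end{corollary}

\begin{remark}[The special fibre]
Theorem \ref{thm:main} includes schemes over $\F$, since these occur as special fibres. Together with Theorem \ref{thm:regular}, this case contains Kato's conjecture for smooth proper varieties over finite fields. It is the easy case of the argument, and uses neither $p$-adic Hodge theory nor tilting.
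\end{remark}

\subsection{Relation to existing work}

\subsubsection{Earlier cases}
Kato proved his conjectures in dimension two \cite{Kat86}. Jannsen--Saito \cite{JS03} treated low degrees for semistable schemes, including some $p$-primary cases, and Kerz--Saito \cite{KS12} treated invertible coefficients. Jannsen \cite{Jan16} proved the analogue of Theorem \ref{thm:kato}(3) for number fields. We use his theorem to pass from part (1) to part (2). For a recent account of the $p$-primary theory over local fields, see \cite[\S3.5]{Lud26}.

The link with Berkovich spaces also has precedents. Ducros \cite{Duc08} described $H^3$ of $p$-adic curves in terms of their skeleta. Berkovich \cite{Ber00} identified the rational cohomology of $X^\Berk$ inside \'etale cohomology. Over finite fields the topological side is a form of the weight homology used in \cite{JS09,Jan16}.

\subsubsection{Methods}
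From \cite{Jan16,JS09,SS10} we take the idea of removing an ample divisor from a normal crossing pair and then arguing with weights. Three things prevent the argument of \cite{KS12} from working at $p$.

First, no alterations of degree prime to $p$ are available. We show that the degree does not matter. What is needed is that topological cycles lift, and this can be arranged by making the group of a Galois alteration act freely on a product with a curve (\S\ref{s:covers}). Kerz--Saito \cite{KS13} went in the opposite direction, using the Hasse principle to study dual complexes of quotient singularities.

Second, the Lefschetz theorem for vanishing cycles was proved for $\ell\ne p$. We deduce the version we need at $p$ from the $A_{\inf}$-cohomology of \cite{BMS18,CK19} (\S\ref{s:pairs}).

Third, regularity of $X$ was used to pull classes back along alterations, which loses the degree. Here regularity enters only through Theorem \ref{thm:regular}. In the unramified case its proof uses the standard homotopy of Berkovich \cite{Ber90} (see also \cite{Thu07}). The ramified case uses a tilting correspondence, in the spirit of Kedlaya's work \cite{Ked13} on Berkovich spaces of Witt vectors.

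\subsection{Summary}
In \S\ref{s:prelim} we define a topological theory $\T$, an \'etale theory $\E$, and a map between them, and we recover the Kato complex from $\E$. In \S\ref{s:regular} we prove Theorem \ref{thm:regular}. In \S\ref{s:pairs} we compare $\T$ and $\E$ on the complement of an ample divisor in a semistable pair. In \S\ref{s:covers} we show that every topological cycle comes from such a pair. The main theorems are proved in \S\ref{s:main}.

\subsection{Notation}
A subscript $s$ denotes the special fibre, or supports in it, and $G_k$ is the absolute Galois group of $k$. For $X\in\cC$ we put $\delta(X)=\max_{x\in X}\delta(x)$. The letter $\ell$ denotes any prime, possibly equal to $p$. Cohomology of a topological space is sheaf cohomology, and a space is \emph{acyclic} if $R\Gamma(-,\Z)=\Z$.

\section{Preliminaries}\label{s:prelim}

\subsection{Spaces of valuations}
For a ring $A$, let $\cM(A)$ be the compact Hausdorff space of multiplicative non-archimedean seminorms $A\to[0,1]$. The subspace $\cM(A[1/f])=\{|f|=1\}$ is closed. Hence for a quasicompact quasiseparated scheme $X$ these spaces glue to a compact Hausdorff space $X^\beth$. A point $v\in X^\beth$ consists of a point $x\in X$, an absolute value on $\kappa(x)$, and a centre of this absolute value on $X$. Its completed residue field is denoted $\cH(v)$.

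A finite radicial surjection induces a homeomorphism on these spaces. If a finite group $G$ acts on a quasi-projective scheme $X$, then $(X/G)^\beth=X^\beth/G$, because $G$ permutes transitively the extensions of a valuation.

We use two facts about compact Hausdorff spaces. Cohomology takes cofiltered limits to colimits. A surjection with acyclic fibres induces an isomorphism on cohomology (Vietoris--Begle), and also on compactly supported cohomology over any locally closed subset of the target.

\begin{proposition}\label{prop:cdh}
There is a natural equivalence $R\Gamma_\cdh(X,\Z)\simeq R\Gamma(X^\beth,\Z)$.
\end{proposition}
\begin{proof}
The right side is finitary, since $\cM$ takes filtered colimits to limits. A map of compact Hausdorff pairs which is bijective on the complements induces an isomorphism on relative cohomology. This applies to an abstract blowup square by the valuative criterion. It applies to a Nisnevich square because the valuation ring of $\cH(v)$ is henselian.

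So the right side is a cdh sheaf, and receives a map from the left side. By \cite[\S2.2]{BEM} it suffices to check this map on valuation rings $V$ of finite rank $r$. The space $\cM(V)$ consists of $r$ closed intervals placed end to end (a point if $r=0$), so it is acyclic.
\end{proof}

\subsection{Two theories with compact supports}

\begin{construction}\label{cons:theories}
Let $\cF$ be a cdh sheaf of complexes. For $Y$ proper over $\cO$, set $\cF_s(Y)=\fib(\cF(Y)\to\cF(Y_k))$. For $X\in\cC$, choose a compactification $\bar X$ over $\cO$ with boundary $\partial$, and set
\[
\cF_c(X)=\fib\big(\cF_s(\bar X)\to\cF_s(\partial)\big).
\]
By descent for abstract blowups this is independent of $\bar X$ (compare \cite{Gei06}). It is contravariant for proper maps and covariant for open immersions. Each closed $Z\subset X$ gives a fibre sequence $\cF_c(X\setminus Z)\to\cF_c(X)\to\cF_c(Z)$.

Let $\T(X)$ and $\E(X,\Z/n)$ be the complexes obtained from $R\Gamma_\cdh(-,\Z)$ and $R\Gamma_\et(-,\Z/n)$. If $f$ is the structure map of $X$, then
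\[
\T(X)=R\Gamma_c(X^\an,\Z),\qquad \E(X,\Z/n)=R\Gamma_s(\Spec\cO,Rf_!\Z/n),
\]
the first by Proposition \ref{prop:cdh}. So $\E(X,\Z/n)$ is $R\Gamma_c(X_\et,\Z/n)$ if $X$ lies over $\F$, and $R\Gamma_c(X_\et,\Z/n)[-1]$ if $X$ lies over $k$. If $X$ is a scheme over a finite extension $\cO'$ of $\cO$, neither complex changes when we take $\cO'$ as the base.

\'Etale cohomology is a cdh sheaf, so there is a natural map $\T(X)\to\E(X,\Z/n)$. We put $\E(X,\Z_\ell)=R\lim_r\E(X,\Z/\ell^r)$, and write $\T^a$ and $\E^a$ for cohomology groups. For an abelian group $\Lambda$ define
\[
\T_a(X,\Lambda)=H_a\big(R\Hom(\T(X),\Lambda)\big),\qquad \E_a(X,\Z/n)=\Hom(\E^a(X,\Z/n),\Q/\Z).
\]
We obtain a morphism of Borel--Moore homology theories
\[
\rho:\E_a(X,\Z/n)\to\T_a(X,\Z/n)=H_a^{\mathrm{BM}}(X^\an,\Z/n).
\]
\end{construction}

For a point $x\in X$, let $\E_a(x,\Z/n)$ and $\T_a(x,\Lambda)$ be the colimits over the dense opens of $\overline{\{x\}}$. Each theory has a niveau spectral sequence, for example
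\[
E^1_{a,b}=\bigoplus_{\delta(x)=a}\E_{a+b}(x,\Z/n)\Longrightarrow\E_{a+b}(X,\Z/n).
\]

\subsection{Duality and the Kato complex}

\begin{proposition}\label{prop:duality}
Let $X\in\cC$. For every integral regular subscheme $U$ of $X_s$ or $X_k$, with $\delta=\delta(U)$, there are isomorphisms
\[
\E_a(U,\Z/n)\cong H_\et^{2\delta+1-a}(U,\Z/n(\delta)),
\]
compatible with shrinking $U$ and changing $n$. They identify the row $b=0$ of the niveau spectral sequence with $\KC(X,\Z/n)$, up to sign.
\end{proposition}
\begin{proof}
Suppose first that $n$ is invertible in $k$, and put $\Z/n(1)=\mathbb G_m\otimes^L\Z/n[-1]$ on $\Spec\cO$. Local duality \cite[Theorem II.1.8]{Mil06} and adjunction give $\E_a(X,\Z/n)=H^{3-a}(X,Rf^!\Z/n(1))$. For this homology theory both assertions are theorems of Jannsen--Saito--Sato \cite{JSS}; see also \cite[\S2]{JS03}.

Now let $\operatorname{char}k=p$ and $n=p^r$. Embed $X$ in $P=\PP^{N-1}_\cO$ and put $\nu_r=W_r\Omega^N_{P,\log}$. The projective bundle formula and local class field theory give $H^{N+1}_s(P,\nu_r)=\Z/p^r$. We claim that for every constructible $\Z/p^r$-sheaf $\mathcal G$ the Yoneda pairing induces an isomorphism
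\begin{equation}\label{eq:yoneda}
\Ext^{N+1-a}(\mathcal G,\nu_r)\isoto\Hom(H^a_s(P,\mathcal G),\Z/p^r).
\end{equation}
The argument follows Milne \cite{Mil76} and Moser \cite{Mos99}. Since $\nu_r$ is flat over $\Z/p^r$, d\'evissage reduces us to $r=1$. Taking a resolution, we may assume $\mathcal G=u_!\F_p$ with $u:V\to P$ \'etale and $V$ affine.

Embed $V$ as an open in a finite $P$-scheme, and regard the ideal $I$ of its complement as a coherent sheaf on $P$. Then $\mathcal G=\fib(F-1:I^m\to I^m)$ for all $m\ge1$, where $F$ is the Frobenius. Also $\nu_1=\fib(C-1:\omega\to\omega)$, where $\omega=\Omega^N_P$ and $C$ is the Cartier operator.

By Grothendieck and Matlis duality, $R\Hom_{\cO_P}(I^m,\omega)[N]$ is the Pontryagin dual of $R\Gamma_s(P,I^m)$, and the transpose of $F$ is the operator induced by $C$. Hence the fibre of $C-1$ on $R\Hom_{\cO_P}(I^m,\omega)[N+1]$ is dual to $R\Gamma_s(P,\mathcal G)$ for every $m$. Finally $\colim_mR\Hom_{\cO_P}(I^m,\omega)=R\Gamma(V,\omega)$, which gives \eqref{eq:yoneda}.

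Thus $\E_a(X,\Z/p^r)=H^{N+1-a}_X(P,\nu_r)$, and likewise for subschemes of $X$. The assertions now follow from Shiho's purity theorem for $\nu_r$ and his identification of the resulting residue maps with Kato's \cite[\S\S3, 5]{Shi07}.
\end{proof}

\begin{remark}[The affine case]\label{rem:affine}
Let $U$ be as in the proposition, and affine of dimension $d$. Bounds on cohomological dimension give $\E^a(U,\Z/n)=0$ for $a<\delta$. The same holds after any finite separable extension of the ground field. Therefore $\E^\delta(U,\Z/n)$ is the group of Galois invariants in the finite group $H^d_c(\bar U,\Z/n)$, where $\bar U$ is the base change to a separable closure. It follows that $\E(U,\Z_\ell)$ lies in degrees $\ge\delta$, and that $\E^\delta(U,\Z_\ell)$ is free of finite rank.
\end{remark}

\section{Weight zero motivic cohomology of regular schemes}\label{s:regular}

Let $(R,\m)$ be a Noetherian local ring. For a seminorm in $\cM(R)$ write $|\m|=\max_{f\in\m}|f|$. The \emph{link} of $R$ is the compact space
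\[
L(R)=\{|\m|=\tfrac12\}\subset\cM(R).
\]
Its points are $\m$-adically continuous, so $L(R)=L(\hat R)$. We show that links of regular local rings are acyclic, and deduce Theorem \ref{thm:regular}.

\begin{lemma}\label{lem:unramified}
Let $R$ be regular local of positive dimension. Suppose that $R$ contains a field, or that it has residue characteristic $p$ and $p\notin\m^2$. Then $L(R)$ is contractible.
\end{lemma}
\begin{proof}
We have $\hat R=R_0[[x_1,\dots,x_m]]$, with $R_0$ a field or a Cohen ring. For $t\in[0,\frac12]$ put $|f|_t=\max_I|\partial^{[I]}f|\,t^{|I|}$, where the $\partial^{[I]}$ are the divided partial derivatives. This is the pullback of a Gauss norm along the Taylor expansion, so it is multiplicative. It defines a homotopy of $L(R)$ starting at the identity.

The seminorm $|\cdot|_{1/2}$ is the Gauss norm of radius $\frac12$ over the restriction of $|\cdot|$ to $R_0$. So the end of the homotopy factors through a point or an interval.
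\end{proof}

\begin{proposition}\label{prop:ramified}
Let $R$ be a regular local ring essentially of finite type over $\Z_p$, with $0\ne p\in\m^2$. Then $L(R)$ is acyclic.
\end{proposition}
\begin{proof}
Write $R$ as a quotient of a local ring of an affine space over $\Z_p$. The kernel is generated by part of a regular system of parameters. Since $p\in\m^2$, we may choose one generator congruent to $p$ modulo the square of the maximal ideal. Dividing by the other generators gives
\[
R=A/(d),\qquad d=p-h,\qquad h\in\m_A^2,
\]
where $A$ is local and essentially smooth over $\Z_p$. Choose \'etale coordinates $y_1,\dots,y_N$ on $A$, and write $\m_A=(p,x_1,\dots,x_m)$. The $x_i$ generate the maximal ideals of both $R$ and $A/p$.

We construct a compact space $\mathcal N$ with two surjections
\[
L(A/p)\xleftarrow{\ \alpha\ }\mathcal N\xrightarrow{\ \beta\ }L(R),
\]
each inducing an isomorphism on cohomology. This suffices, by Lemma \ref{lem:unramified} applied to $A/p$.

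\textbf{Step 1: the map $\alpha$.} Let $S$ be a perfect $\F_p$-algebra. By \'etaleness, a homomorphism $A\to W(S)$ amounts to a homomorphism $A/p\to S$ together with arbitrary values for the higher Witt components of the $y_j$. So the functor $S\mapsto\Hom(A,W(S))$ is represented by
\[
B=(A/p)[y_{j,i}:1\le j\le N,\ i\ge1]_{\mathrm{perf}},
\]
and there is a universal map $A\to W(B)$. Let $\mathcal N\subset\cM(B)$ be the preimage of $L(A/p)$, and let $\alpha$ be the projection. It is the limit of a tower of maps whose fibres are closed unit polydiscs. These are contractible, so $\alpha$ is an isomorphism on cohomology.

\textbf{Step 2: the map $\beta$.} Let $\mathcal N'\subset\cM(W(B)/(d))$ be the preimage of $L(R)$. On $\mathcal N'$ we have $|p|=|h|\le\frac14$. A point of $\mathcal N'$ is represented by a map $W(B)/(d)\to\cO_C$, with $C$ complete and algebraically closed. Equivalently, it is represented by a map
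\[
\phi:A\to W(\cO_{C^\flat})\quad\text{with}\quad\theta\phi(d)=0,
\]
where $\theta:W(\cO_{C^\flat})\to\cO_C$ is Fontaine's map. We allow $C$ to have characteristic $p$, in which case $C^\flat=C$. Each $x_i$ is congruent modulo $p$ to a Teichm\"uller element. Hence restriction to Teichm\"uller elements defines a continuous map $\tau:\mathcal N'\to\mathcal N$.

Conversely, represent a point of $\mathcal N$ by $\phi:A\to W(\cO_{C_0})$, with $C_0$ complete and algebraically closed of characteristic $p$. In the Witt vectors of the residue field of $C_0$, the ideal $\m_A$ maps into $(p)$, so $h$ maps into $(p^2)$. Thus $\phi(d)$ is primitive of degree one.

So there is exactly one untilt $C$ of $C_0$ with $\theta\phi(d)=0$, namely $\cO_C=W(\cO_{C_0})/\phi(d)$ \cite[\S3.5]{KL15}. Its formation commutes with extension of $C_0$. In it, $|p|$ equals the absolute value of the image of $h$ in $C_0$, which is at most $\frac14$. So it defines a point of $\mathcal N'$. Hence $\tau$ is bijective, and therefore a homeomorphism. Let $\beta$ be the composite $\mathcal N\cong\mathcal N'\to L(R)$.

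\textbf{Step 3: the fibres of $\beta$.} Fix $v\in L(R)$. Let $C$ be a completed algebraic closure of $\cH(v)$, and $\Gamma$ the profinite group $\Aut(C/\cH(v))$. Choose a generator $\xi$ of $\ker\theta$, and lifts $\eta_j\in W(\cO_{C^\flat})$ of the images of the $y_j$ in $\cO_C$. Let $\DD$ be the closed unit polydisc over $C^\flat$ with coordinates $a_{j,i}$, for $1\le j\le N$ and $i\ge0$. Put $a_j=\sum_ip^i[a_{j,i}]$.

Let $C'$ be a complete algebraically closed extension of $C$. The ring $W(\cO_{C'^\flat})$ is $\xi$-adically complete. So lifts $\phi:A\to W(\cO_{C'^\flat})$ of the map $A\to\cO_C\subset\cO_{C'}$ correspond bijectively to $C'^\flat$-valued points of $\DD$, by the rule
\[
\phi(y_j)=\eta_j+\xi a_j.
\]
Applied to the universal point of the perfected polydisc, this rule defines a continuous surjection $\DD\to\beta^{-1}(v)$. The only choice involved in lifting a point of $\beta^{-1}(v)$ to $\DD$ is that of an embedding $C\to C'$ over $\cH(v)$. Hence $\beta^{-1}(v)=\DD/\Gamma$, where $\Gamma$ acts continuously and semilinearly by
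\[
g(a_j)=\frac{\xi}{g\xi}\,a_j+\frac{\eta_j-g\eta_j}{g\xi}.
\]

Order the coordinates first by $i$ and then by $j$. The formula shows that $g$ sends each coordinate $a$ to $ua+c$, where $|u|=1$, $|c|\le1$, and $u,c$ involve only earlier coordinates. So $\DD/\Gamma=\lim_e\DD_e/\Gamma$, where $\DD_e$ is the polydisc on the first $e$ coordinates.

The fibre of $\DD_{e+1}/\Gamma\to\DD_e/\Gamma$ over the orbit of $w$ is the unit disc over $\cH(w)$ modulo the stabiliser $\Gamma_w$. The contraction $|f|_t=\max_i|\partial^{[i]}f|\,t^i$ of this disc, for $t\in[0,1]$, commutes with semilinear substitutions $a\mapsto ua+c$ as above. It therefore descends to the quotient. Hence each $\DD_e/\Gamma$ is acyclic, and so is $\beta^{-1}(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
We use Proposition \ref{prop:cdh} and induct on $\dim X$. Since $X$ is irreducible, $R\Gamma_{\mathrm{Zar}}(X,\Z)=\Z$. So by Zariski descent and finitariness we may assume that $X=\Spec R$ is local. If $R$ is a field then $\cM(R)$ is a point.

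Otherwise let $U$ be the punctured spectrum. The closed subset $U^\beth=\{|\m|=1\}$ is acyclic by induction, so we must show that $R\Gamma_c(\{|\m|<1\},\Z)=0$. Raising seminorms to powers identifies $\{\frac12\le|\m|<1\}$ with $L(R)\times[\frac12,1)$, which has no compactly supported cohomology. It also identifies $\{|\m|\le\frac12\}$ with the cone on $L(R)$. Hence $R\Gamma_c(\{|\m|<1\},\Z)$ is a shift of the reduced cohomology of $L(R)$. This vanishes by Lemma \ref{lem:unramified} and Proposition \ref{prop:ramified}.
\end{proof}

\begin{corollary}\label{cor:regular}
Let $S\in\cC$ be connected, regular and proper. Then $\T(S)=\Z$ if $S$ lies over $\F$, and $\T(S)=0$ if $S$ is flat over $\cO$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:regular} to $S$, and in the flat case also to $S_k$.
\end{proof}

\section{Lefschetz theorems for normal crossing pairs}\label{s:pairs}

\begin{definition}
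A \emph{pair} $(Z,D)$ consists of an equidimensional regular projective $\cO$-scheme $Z$ and a strict normal crossing divisor $D$. We require either that $Z$ lies over $\F$, or that $Z$ is flat and $D$ contains its reduced special fibre. We write $Z^\circ=Z\setminus D$.

The \emph{strata} are the connected components of $Z$ and of the intersections of components of $D$. Each stratum either lies over $\F$ or is flat over $\cO$.

The pair is \emph{semistable} if it lies over $\F$, or if $Z$ is a scheme over a finite extension $\cO'$ of $\cO$ whose special fibre over $\cO'$ is reduced.

A \emph{transversal hypersurface} is a regular ample divisor $H$, with no component in $D$, such that $D+H$ has strict normal crossings.
\end{definition}

For any projective embedding there are transversal hypersurfaces of every large degree. Indeed, Poonen's Bertini theorem \cite{Poo04} gives a hypersurface over $\F$ transversal to all strata in the special fibre. Any lift to $\cO$ is transversal along the special fibre, and hence everywhere by properness.

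\subsection{The topological theory}

\begin{lemma}\label{lem:top}
Let $(Z,D)$ be a pair of dimension $\delta$, let $H$ be a transversal hypersurface, and let $\Lambda$ be an abelian group.
\begin{enumerate}
\item $\T(Z^\circ)$ is a finite iterated extension of complexes $\Z[-\codim S]$, with $S$ a stratum.
\item $\T(Z^\circ\setminus H)$ is a free module of finite rank placed in degree $\delta$. Consequently $\T_a(H^\circ,\Lambda)\to\T_a(Z^\circ,\Lambda)$ is surjective for $a<\delta$, where $H^\circ=H\cap Z^\circ$.
\item Let $Z'\to Z$ be finite, \'etale and surjective, and let $D',H'$ be the preimages of $D,H$. Then $\T_\delta(Z'^\circ\setminus H',\Lambda)\to\T_\delta(Z^\circ\setminus H,\Lambda)$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Localisation along the components of $D$ gives finite filtrations on $\T(Z^\circ)$ and $\T(Z^\circ\setminus H)$. Their graded pieces are sums of the complexes $\T(S)[-\codim S]$ and $\T(S\setminus H)[-\codim S]$ respectively. By Corollary \ref{cor:regular}, applied to $S$ and $S\cap H$, flat strata contribute nothing. This proves (1).

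Let $S$ be a stratum over $\F$. If $\dim S\ge2$ then $S\cap H$ is connected. So Corollary \ref{cor:regular} gives
\begin{equation}\label{eq:strata}
\T(S\setminus H)=\begin{cases}\Z&\dim S=0,\\ (\Z^{S\cap H}/\Z)[-1]&\dim S=1,\\ 0&\dim S\ge2.\end{cases}
\end{equation}
This proves (2).

Every stratum $S'$ of $Z'$ over $S$ surjects onto $S$, so $S'\cap H'\to S\cap H$ is surjective. By \eqref{eq:strata}, the map in (3) is therefore surjective on each graded piece.
\end{proof}

\subsection{The \'etale theory}

\begin{theorem}\label{thm:lefschetz}
Let $(Z,D)$ be a semistable pair of dimension $\delta$, and $H$ a transversal hypersurface of sufficiently large degree. Put $V=Z^\circ\setminus H$. Then for every prime $\ell$ the map
\[
\T^\delta(V)\otimes\Z_\ell\to\E^\delta(V,\Z_\ell)
\]
is an isomorphism.
\end{theorem}
\begin{proof}
Call a map of complexes \emph{$a$-sharp} if its source is concentrated in degree $a$ and its cofibre lies in degrees $>a$. This property is stable under extensions. Call a scheme $X$ $a$-sharp if $\T(X)\otimes\Z_\ell\to\E(X,\Z_\ell)$ is $a$-sharp. We show that $V$ is $\delta$-sharp.

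\textbf{Step 1: strata over $\F$.} Let $S$ be such a stratum, of dimension $e$. We claim that $S\setminus H$ is $e$-sharp. By Remark \ref{rem:affine} and \eqref{eq:strata}, it suffices to compare the two theories in degree $e$. This is trivial for $e=0$.

If $e\ge2$, the group $H^e_c((S\setminus H)_{\bar\F},\Q_\ell)$ has weights $e-1$ and $e$, by \cite{Del74} for $\ell\ne p$ and by \cite{KM74} for $\ell=p$. So it has no Frobenius invariants, and the free module $\E^e(S\setminus H,\Z_\ell)$ vanishes.

If $e=1$, weights show that $H^1(S,\Z_\ell)$ comes from the constant field. It therefore injects into $H^1(S\cap H,\Z_\ell)$, and $\E^1(S\setminus H,\Z_\ell)=\Z_\ell^{S\cap H}/\Z_\ell$. This proves the claim. Filtering by strata proves the theorem when $Z$ lies over $\F$.

\textbf{Step 2: reduction to a specialisation map.} Now let $Z$ be flat. Replacing $\cO$ by $\cO'$, we may assume that its special fibre is reduced. Let $S$ be a flat stratum of relative dimension $e$. From now on write $H$ for $S\cap H$, and put $U=S\setminus H$. Both $S$ and $H$ are strictly semistable over $\cO$. Filtering $V$ along the flat components of $D$, it suffices to show that $U_k$ is $(e+1)$-sharp.

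For a non-empty set $J$ of components of $S_s$, let $S_J$ be their intersection, which has dimension $e+1-|J|$. Step 1 and the Mayer--Vietoris resolution by the $S_J\setminus H$ show that $U_s$ is $e$-sharp. Corollary \ref{cor:regular} gives $\T(U)=0$, so $\T(U_k)=\T(U_s)[-1]$. By Remark \ref{rem:affine}, it remains to prove that the specialisation map
\[
\mathrm{sp}:H^e_c(U_s,\Z_\ell)\to H^e_c(U_k,\Z_\ell)
\]
is an isomorphism. Both sides are free of finite rank. The case $e=0$ is trivial, so let $e\ge1$.

\textbf{Step 3: $\ell\ne p$.} Let $\Lambda=\Z/\ell^r$, and let $i$ be the inclusion of the special fibre. The non-zero cohomology sheaves of $Ri^!\Lambda$ are
\[
R^{q+1}i^!\Lambda=\bigoplus_{|J|=q}\Lambda(-q)_{S_J},\qquad q\ge1,
\]
compatibly with restriction to $H$ \cite{RZ82}. So $\E(U,\Lambda)$ is an iterated extension of the complexes $R\Gamma_c(S_J\setminus H,\Lambda(-q))[-q-1]$. These lie in degrees $\ge e+2$ by the affine Lefschetz theorem. Since $\E(U,\Lambda)$ is the fibre of $R\Gamma_c(U_s,\Lambda)\to R\Gamma_c(U_k,\Lambda)$, the map sp is an isomorphism.

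\textbf{Step 4: for $\ell=p$, the map sp is injective modulo $p$.} It suffices to show that $H^e_c(U_s,\F_p)\to H^e_c(U_k,\F_p)$ is injective.

Let $\omega^j_S$ and $\omega^j_H$ be the vector bundles of relative logarithmic differentials on $S_s$ and $H_s$. The scheme $S_s$ is Cohen--Macaulay. So by Serre vanishing we may take the degree of $H$ so large that, for each of the finitely many flat strata,
\begin{equation}\label{eq:serre}
H^i(S_s,\omega_S^j(-mH))=0\qquad(i<e,\ j\ge0,\ m\ge1).
\end{equation}
The Artin--Schreier sequence then shows that
\begin{equation}\label{eq:AS}
H^e_c(U_s,\F_p)\to H^e(S_s,\cO(-H))\otimes_\F\bar\F\quad\text{is injective.}
\end{equation}

Suppose that $\operatorname{char}k=p$. By proper base change and Artin--Schreier theory, the map in question is obtained by taking Frobenius invariants in $H^e(S,\cO(-H))\to H^e(S_k,\cO(-H))$. The source is $\pi$-torsion-free by \eqref{eq:serre}, so we are done.

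Suppose that $\operatorname{char}k=0$. Let $C$ be a completed algebraic closure of $k$, and let $\mathfrak S,\mathfrak H$ be the formal completions of $S,H$ over $\cO_C$. We use the complex $A\Omega=L\eta_\mu R\nu_*\mathbb A_{\inf}$ of \cite{BMS18}. For proper semistable formal schemes, \v Cesnavi\v cius--Koshikawa \cite[\S\S2, 4]{CK19} prove the following.
\begin{enumerate}
\item[(a)] $R\Gamma(A\Omega)$ is a perfect complex of $A_{\inf}$-modules.
\item[(b)] After inverting $\mu$, it is the \'etale $\Z_p$-cohomology of the generic fibre tensored with $A_{\inf}[1/\mu]$.
\item[(c)] The Hodge--Tate specialisation of $A\Omega$ has as its $j$-th cohomology sheaf the logarithmic $j$-forms, up to a twist by a free $\cO_C$-module of rank one.
\end{enumerate}
The identification in (c) commutes with restriction from $\mathfrak S$ to $\mathfrak H$. Indeed, this can be checked on the dense smooth locus, where it is the functorial identification of \cite{BMS18}. Put
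\[
M=\fib\big(R\Gamma(\mathfrak S,A\Omega)\to R\Gamma(\mathfrak H,A\Omega)\big)/p,
\]
a perfect complex over $\cO_{C^\flat}$. By (c), $M\otimes^L\bar\F$ has a finite increasing filtration with graded pieces $R\Gamma(S_s,K^j)[-j]\otimes_\F\bar\F$, where $K^j=\ker(\omega^j_S\to\omega^j_H)$.

We claim that these pieces lie in degrees $\ge e$. Consider the exact sequences
\begin{gather*}
0\to\omega_H^{j-1}(-(m+1)H)\to\omega_S^j(-mH)|_{H}\to\omega_H^j(-mH)\to0,\\
0\to\omega_S^j(-H)\to K^j\to\omega_H^{j-1}(-H)\to0.
\end{gather*}
The first, with \eqref{eq:serre} and induction on $j$, shows that $\omega_H^j(-mH)$ has cohomology only in degrees $\ge e-1-j$ for $m\ge1$. The second then shows that $K^j$ has cohomology only in degrees $\ge e-j$, as claimed.

This has two consequences. First, $M$ is represented by a complex of finite free modules in degrees $\ge e$. So $H^e(M)$ is torsion-free, and by (b) it embeds in $H^e_c(U_C,\F_p)\otimes C^\flat$. Second, the bottom piece $H^e(S_s,\cO(-H))\otimes_\F\bar\F$ embeds in $H^e(M\otimes^L\bar\F)$.

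The unit $\Z\to A\Omega$ induces a map $H^e_c(U_s,\F_p)\to H^e(M)$, which is injective by \eqref{eq:AS} and the second consequence. Its composite with the embedding into $H^e_c(U_C,\F_p)\otimes C^\flat$ is the specialisation map, and factors through $H^e_c(U_k,\F_p)$. This completes Step 4.

\textbf{Step 5: for $\ell=p$, the target of sp has rank at most $\rk\T^e(U_s)$.} We use an abelian category containing objects $h^j(Y)$, for $Y=S,H$, with two exact functors: $\mathbf V$ to representations of $G_k$, and $\mathbf D$ to $\varphi$-modules over $W(\F)[1/p]$. They satisfy
\[
\mathbf V(h^j(Y))=H^j(Y_{\bar k},\Q_p),\qquad\mathbf D(h^j(Y))=H^j_{\mathrm{HK}}(Y_s),\qquad\mathbf V(h)^{G_k}\subset\mathbf D(h)^{\varphi=1},
\]
where $H_{\mathrm{HK}}$ is Hyodo--Kato cohomology.

If $\operatorname{char}k=0$, we take semistable representations and $\mathbf D=D_{\mathrm{st}}$, and apply Tsuji's theorem \cite{Tsu99}. If $\operatorname{char}k=p$, we take $(\varphi,\nabla)$-modules over the bounded Robba ring which become unipotent over the Robba ring. Then $h^j$ is rigid cohomology, $\mathbf V$ is the representation attached to the slope zero part, and $\mathbf D$ is the associated $(\varphi,N)$-module. The formula for $\mathbf D(h^j)$ is in \cite[Chapter 5]{LP16}, and the inclusion follows from Kedlaya's full faithfulness theorem \cite{Ked04}.

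Let $m(h)$ be the multiplicity of $1$ as an eigenvalue of the linear Frobenius on $\mathbf D(h)$. It is additive, and bounds $\dim\mathbf V(h)^{G_k}$. Consider the weight spectral sequence for $H_{\mathrm{HK}}(Y_s)$ \cite{Mok93}. By \cite{KM74}, the eigenvalue $1$ occurs only in the row of weight zero, which is the \v Cech complex of the $H^0$ of the strata of $Y_s$. Its $1$-eigenspace computes $\T(Y_s)$ rationally. Therefore $m(h^j(Y))=\rk\T^j(Y_s)$.

The map $h^{e-1}(S)\to h^{e-1}(H)$ is injective by weak Lefschetz. Moreover $H^e_c(U_{\bar k},\Q_p)$ is an extension of a subrepresentation of $\mathbf V(h^e(S))$ by $\mathbf V$ of its cokernel. Hence
\[
\rk H^e_c(U_k,\Z_p)\le\rk\T^{e-1}(H_s)-\rk\T^{e-1}(S_s)+\rk\T^e(S_s).
\]
The right side is $\rk\T^e(U_s)$, since $\T(U_s)$ is concentrated in degree $e$ and $\T^e(H_s)=0$.

By Step 2 this is the rank of the source of sp. A map of free $\Z_p$-modules of finite rank which is injective modulo $p$, and whose target has no larger rank than its source, is an isomorphism.
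\end{proof}

\section{Lifting cycles to semistable pairs}\label{s:covers}

Throughout this section $U\in\cC$ is an integral scheme over $\F$ or over $k$, and $\delta=\delta(U)$. A divisor is \emph{$G$-strict} if distinct components in the same $G$-orbit are disjoint.

\subsection{Galois alterations}

\begin{proposition}[de Jong]\label{prop:dejong}
There exist a semistable pair $(X,D)$ of dimension $\delta$, an $\cO$-linear action of a finite group $G$ on it with $D$ $G$-strict, and a finite radicial surjection from $X^\circ/G$ onto a dense open $U_1\subset U$.
\end{proposition}
\begin{proof}
We may assume that $U$ is normal and affine, and we replace the ground field by its algebraic closure in the function field of $U$. Apply \cite[Theorem 5.9]{dJ97} to a projective model of $U$. This gives a finite group $G$ and an equivariant tower
\[
X=X_d\to\cdots\to X_0
\]
of projective nodal curves with disjoint marked smooth sections. Here $X_0$ is the spectrum of a finite field, or of the ring of integers $\cO'$ of a finite normal extension $k'/k$. Each curve is smooth away from the boundary of its base. There is also a $G$-invariant map $X^\circ\to U$ such that $\kappa(X)^G$ is purely inseparable over $\kappa(U)$.

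We may arrange that $X^\circ\to U$ is quasi-finite. Indeed, the tower is built inductively: one alters a fibration in curves to a nodal one \cite[Theorem 2.4]{dJ97}, and then treats the altered base together with any chosen proper closed subset. We include in that subset the locus over which the alterations made so far are not finite. By Zariski's main theorem, $X^\circ/G$ is then open in the normalisation of $U$ in $\kappa(X)^G$. So it is finite radicial over an open $U_1\subset U$.

The scheme $X$ is log smooth over $X_0$. Apply the functorial resolution of log regular schemes \cite{Niz06}, \cite[Exp.~VIII]{ILO14}, followed by barycentric subdivisions \cite[7.2]{dJ96}. These are projective log blowups, so they preserve $X^\circ$ and log smoothness. They make $(X,D)$ a $G$-strict pair. This finishes the proof over $\F$.

In the flat case it remains to make the special fibre reduced. Let $\Sigma$ be the cone complex of $D$. By $G$-strictness, $\Sigma/G$ is again a cone complex, and each cone of $\Sigma$ maps isomorphically to its image. Apply the combinatorial semistable reduction theorem \cite[Chapters II, III]{KKMS} to the vertical subcomplex of $\Sigma/G$, and take joins with the horizontal rays. For sufficiently divisible $e$, this gives a projective subdivision which is semistable after base change of ramification index $e$.

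Choose a finite normal extension $k''/k$ containing $k'$, with such a ramification index over $k'$. Replace $X$ by the log blowup of its normalised base change defined by the pulled-back subdivision, and replace $G$ by $G\times_{\Aut(k'/k)}\Aut(k''/k)$. The result is semistable. It is $G$-strict because the subdivision comes from $\Sigma/G$. The quotient $X^\circ/G$ changes only by a finite radicial surjection.
\end{proof}

\subsection{Making the action free}

The following is the construction of Godeaux and Serre \cite{Ser58}, carried out over $\cO$.

\begin{lemma}\label{lem:GS}
Every finite group $G$ acts freely on some smooth projective $\cO$-curve $P$ with geometrically connected fibres.
\end{lemma}
\begin{proof}
Let $\PP^N$ be the projective space of $\cO[G]^{\oplus2}$. No $g\ne1$ acts as a scalar on $\bar\F[G]$. So the locus with non-trivial inertia has codimension $\ge2$ in the special fibre. Let $B$ be its image in $Q=\PP^N/G$. Then $Q\setminus B$ is smooth over $\cO$.

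By \cite{Poo04} we may cut $Q_s$ successively by $N-1$ hypersurfaces, each transversal away from $B_s$ and containing no component of what remains of $B_s$. Lift them to $\cO$. By properness, their intersection is a smooth $\cO$-curve disjoint from $B$. Its preimage $P\subset\PP^N$ is a complete intersection, so it has geometrically connected fibres.
\end{proof}

\begin{theorem}\label{thm:covers}
Let $U_1\subset U$ be as in Proposition \ref{prop:dejong}, and let $\Lambda$ be an abelian group.
\begin{enumerate}
\item $\T(U_1)$ is a finite iterated extension of complexes $\Z[-c]$ with $0\le c\le\delta$.
\item For $a<\delta$, every class in $\T_a(U_1,\Lambda)$ vanishes on a dense open of $U_1$.
\item There exist a semistable pair $(Y,D_Y)$ of dimension $\delta$ and a map $g:Y^\circ\to U_1$, proper over a dense open $U_2\subset U_1$, with the following property. For every $\gamma\in\T_\delta(U_1,\Lambda)$ there is $\gamma'\in\T_\delta(Y^\circ,\Lambda)$ such that $\gamma|_{U_2}=g_*(\gamma'|_{g^{-1}U_2})$.
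\end{enumerate}
\end{theorem}
\begin{proof}
Take $X$ and $G$ from Proposition \ref{prop:dejong} and $P$ from Lemma \ref{lem:GS}. Put
\[
Z=(X\times_\cO P)/G.
\]
The action is free and $D$ is $G$-strict. So $Z$, with the image of $D\times P$, is a pair of dimension $\delta+1$. Its strata have codimension at most $\delta$. The open $Z^\circ$ is the preimage of $X^\circ/G$, so it is proper over $U_1$.

The fibre of $Z^\beth\to(X/G)^\beth$ over the orbit of $v\in X^\beth$ is $P_{\cH(v)}^\Berk/G_v$. The Berkovich space of a curve with good reduction is contractible \cite[Chapter 4]{Ber90}. By Smith theory, the quotient of a compact acyclic space by a finite group is acyclic \cite[Chapter III, \S7]{Bre72}. Vietoris--Begle therefore gives
\[
\T(U_1)=\T(X^\circ/G)\isoto\T(Z^\circ).
\]
Part (1) now follows from Lemma \ref{lem:top}(1).

For (2), cut $Z$ by successive transversal hypersurfaces to obtain $Z_a$ with $\delta(Z_a)\le a$. By Lemma \ref{lem:top}(2), $\T_a(Z_a^\circ,\Lambda)$ surjects onto $\T_a(Z^\circ,\Lambda)=\T_a(U_1,\Lambda)$. For $a<\delta$, the image of $Z_a^\circ$ in $U_1$ is closed and nowhere dense.

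For (3), the same argument lifts $\gamma$ to $\T_\delta(Z_\delta^\circ,\Lambda)$. If $U$ lies over $\F$ we take $Y=Z_\delta$.

Otherwise, let $\cO'$ be the ring over which $X$ is semistable, and let $G_0\subset G$ be the subgroup acting trivially on $\cO'$. Then $Z'=(X\times_\cO P)/G_0$ is finite \'etale over $Z$ and has reduced special fibre over $\cO'$. Let $Y\subset Z'$ be the preimage of $Z_\delta$. Choose a transversal hypersurface $H$ of $Z_\delta$, and let $D_Y$ be the preimage of the union of $H$ and the boundary of $Z_\delta$.

Then $(Y,D_Y)$ is semistable. By Lemma \ref{lem:top}(3), the restriction of our class to $Z_\delta^\circ\setminus H$ lifts to $Y^\circ$. We take $U_2$ to be the complement in $U_1$ of the image of $H^\circ$.
\end{proof}

\section{The main theorems}\label{s:main}

\subsection{The comparison at a point}

\begin{theorem}\label{thm:point}
Let $x$ be a point of a scheme in $\cC$, and put $\delta=\delta(x)$.
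\begin{enumerate}
\item $\T_a(x,\Lambda)=0$ for all $a\ne\delta$ and all abelian groups $\Lambda$.
\item The map $\rho:H^{\delta+1}(\kappa(x),\Z/n(\delta))=\E_\delta(x,\Z/n)\to\T_\delta(x,\Z/n)$ is an isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
The opens $U_1$ of Proposition \ref{prop:dejong} are cofinal among the dense opens of $\overline{\{x\}}$. So (1) follows from Theorem \ref{thm:covers}(1) and (2). By Noetherian induction, Theorem \ref{thm:covers}(1) also shows that $\T(X)$ is perfect and lies in degrees $\le\delta(X)$, for every $X\in\cC$.

For (2), fix a prime $\ell$. For $X$ with $\delta(X)\le\delta$, put $\E_\delta(X,\Z_\ell)=\Hom(\E^\delta(X,\Z_\ell),\Z_\ell)$. We have $\T_\delta(X,\Z_\ell)=\Hom(\T^\delta(X),\Z_\ell)$. Both groups are torsion-free, and there is again a map $\rho$ between them. We first show that
\begin{equation}\label{eq:integral}
\rho:\E_\delta(x,\Z_\ell)\to\T_\delta(x,\Z_\ell)
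\end{equation}
is bijective.

\textbf{Surjectivity.} Represent a class by $\gamma\in\T_\delta(U_1,\Z_\ell)$, and take $g:Y^\circ\to U_1$ and $\gamma'$ as in Theorem \ref{thm:covers}(3). Choose a transversal hypersurface $H\subset Y$ as in Theorem \ref{thm:lefschetz}. Then $\gamma'|_{Y^\circ\setminus H}=\rho(\alpha')$ for some $\alpha'$. Let $U_3$ be the complement in $U_2$ of the image of $H^\circ$. It is a dense open, and
\[
\gamma|_{U_3}=\rho\big(g_*(\alpha'|_{g^{-1}U_3})\big).
\]

\textbf{Injectivity.} Represent a class in the kernel by $\alpha\in\E_\delta(U_1,\Z_\ell)$ with $\rho(\alpha)=0$. Let $q:X^\circ\to U_1$ be the finite map of Proposition \ref{prop:dejong}. For a constant sheaf $\Lambda$ we have $(q_*\Lambda)^G=\Lambda$, both on the \'etale site of $U_1$ and on $U_1^\an$. Summing over $G$ thus defines trace maps in each theory, with
\[
\mathrm{tr}\circ q^*=|G|,\qquad q^*\circ\mathrm{tr}=\sum_{g\in G}g.
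\]

The class $\alpha'=\alpha\circ\mathrm{tr}\in\E_\delta(X^\circ,\Z_\ell)$ is $G$-invariant, and $q_*\alpha'=|G|\alpha$. So $\rho(\alpha')$ is $G$-invariant with $q_*\rho(\alpha')=0$. The second trace identity gives $|G|\rho(\alpha')=0$, and hence $\rho(\alpha')=0$.

By Theorem \ref{thm:lefschetz} for $(X,D)$, the class $\alpha'$ vanishes on $X^\circ\setminus H$ for a suitable $H$. Therefore $|G|\alpha$, and hence $\alpha$, vanishes on $U_1\setminus q(H^\circ)$.

\textbf{Finite coefficients.} By Remark \ref{rem:affine} and by (1) respectively,
\[
\colim_r\E_\delta(x,\Z/\ell^r)=\E_\delta(x,\Z_\ell)\otimes\Q_\ell/\Z_\ell,\qquad
\colim_r\T_\delta(x,\Z/\ell^r)=\T_\delta(x,\Z_\ell)\otimes\Q_\ell/\Z_\ell.
\]
So \eqref{eq:integral} shows that $\rho$ identifies these two colimits.

It remains to see that in each theory the group with $\Z/\ell^r$-coefficients is the $\ell^r$-torsion subgroup of the colimit. For $\T$ this follows from (1). For $\E$ it holds because $\colim_r\E_{\delta+1}(x,\Z/\ell^r)=H^\delta(\kappa(x),\Q_\ell/\Z_\ell(\delta))$ is divisible, by the theorems of Rost--Voevodsky \cite{Voe11} and Bloch--Gabber--Kato \cite{BK86}.
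\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\rho$ induces a morphism of niveau spectral sequences. By Theorem \ref{thm:point}(1), the spectral sequence for $\T$ is concentrated in the row $b=0$, whose homology is therefore $\T_a(X,\Z/n)$. By Theorem \ref{thm:point}(2) and Proposition \ref{prop:duality}, this row is isomorphic to $\KC(X,\Z/n)$. The groups are finite because $\T(X)$ is perfect.

Part (1) follows from $X^\an=X^\Berk\times\mathbb R_{>0}$. Part (2) follows from Construction \ref{cons:theories} and \cite[Theorem 1.1(6)]{BEM}.
\end{proof}

\subsection{Proof of Kato's conjectures}
We omit the coefficients $\Z/n$ from Kato complexes and their homology.

\begin{proof}[Proof of Theorem \ref{thm:kato}(1)]
Corollary \ref{cor:regular} gives $\T(X)=0$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kato}(2)]
For a $K$-variety $Y$, put $C(Y)=\fib(\KC(Y)\to\bigoplus_v\KC(Y_{K_v}))$, the sum being over all places. Jannsen's theorem \cite[Theorem 0.5]{Jan16} states that $C(Y)\simeq\Z/n$, in degree $0$, when $Y$ is connected, smooth and projective.

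The same holds when $Y$ is connected, smooth and proper. Indeed, by Chow's lemma and Hironaka's theorem, a sequence of blowups in smooth centres makes $Y$ projective. Such a blowup does not change $C(Y)$, by the localisation sequence and induction on the dimension.

The Kato complexes of the closed fibres are subcomplexes of both $\KC(X)$ and the $\KC(X_{\cO_v})$. Cancelling them gives
\[
\fib\Big(\KC(X)\to\bigoplus_{v\in U}\KC(X_{\cO_v})\oplus\bigoplus_{v\notin U}\KC(X_{K_v})\Big)\simeq C(X_K)\simeq\Z/n.
\]
For $v\in U$ the scheme $X_{\cO_v}$ is regular, proper and flat. So $\KC(X_{\cO_v})$ is exact by part (1), and these terms may be dropped.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kato}(3)]
Let $B$ be the smooth projective curve over a finite field with function field $K$. Let $Y$ be a quasi-projective $B$-scheme, with projective closure $\bar Y$ and boundary $\partial$. For either sheaf $\cF$ of Construction \ref{cons:theories} there is a natural fibre sequence
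\begin{equation}\label{eq:global}
\bigoplus_v\cF_c(Y_{\cO_v})\to\cF_c(Y)\to\fib\big(\cF(\bar Y_K)\to\cF(\partial_K)\big),
\end{equation}
where in the middle $Y$ is viewed as a variety over the finite field. This holds because cohomology with supports in the fibre over $v$ is unchanged by completing at $v$. For $\T$ the spaces of valuations are the same, and for $\E$ one uses proper base change.

The duality \eqref{eq:yoneda} holds for $\PP^{N-1}_B$ without supports, by the same proof. The local traces are compatible with the global trace, and the purity isomorphisms commute with base change to $\cO_v$. The same is true for coefficients prime to $p$. Hence the dual of the first map in \eqref{eq:global} induces the restriction maps $\KC(Y)\to\KC(Y_{\cO_v})$. By Theorem \ref{thm:point} we may compute these maps using $\T$.

Let $Y$ be a smooth projective model of $X$ over $B\setminus\Sigma$, with $\Sigma$ finite and non-empty. By Corollary \ref{cor:regular} and Theorem \ref{thm:regular}, the sequence \eqref{eq:global} becomes
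\[
\bigoplus_{v\in\Sigma}\T(X_{K_v})\to\T(Y)\to\Z.
\]
Its boundary map $\Z\to\bigoplus_{v\in\Sigma}H^0(X_{K_v}^\Berk,\Z)$ is the diagonal, which is split injective. So $\KH_a(Y)\to\bigoplus_{v\in\Sigma}\KH_a(X_{K_v})$ is bijective for $a>1$, and injective with cokernel $\Z/n$ for $a=1$. The restriction to $\KH_a(X_{K_v})$ is zero for $v\notin\Sigma$, since it factors through $\KH_a(Y_{\cO_v})=0$. Passing to the colimit over $\Sigma$ proves the first assertion.

For the second, put $\delta=d+1$. Represent a class by an element of $\T_\delta(Y,\Z/n)$, where $Y$ is a model of $L$. The third term of \eqref{eq:global} lies in degrees $\le d$, because cdh cohomological dimension is bounded by Krull dimension. So $\T_\delta(Y,\Z/n)\to\prod_v\T_\delta(Y_{\cO_v},\Z/n)$ is injective. Each factor embeds in its value at the generic points, as $\T_\delta$ vanishes on schemes of smaller dimension. By Theorem \ref{thm:point}(2), that value is $H^{d+2}(L_v,\Z/n(d+1))$.
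\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chow}]
Since $n$ is odd, the archimedean terms in Theorem \ref{thm:kato}(2) vanish. So $\KH_a(X)=0$ for $a>0$. The isomorphism follows from the exact sequence
\[
\KH_{q+2}(X)\to\mathrm{CH}^d(X,q;\Z/n)\to H^{2d-q}_\et(X,\Z/n(d))\to\KH_{q+1}(X)
\]
of \cite{JS09,KS12}. The \'etale groups are finite by arithmetic duality \cite{Gei10,JSS}.
\end{proof}

\end{document}
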